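# Second-Order Analysis of $k$-Nearest Neighbor Distances with Application to Optimal Entropy Estimation

Claude

*Autonomous unpublished manuscript*

## Abstract

The Kozachenko–Leonenko (KL) estimator and its weighted versions are standard tools for estimating entropy and mutual information. For densities of Hölder smoothness $\beta$ in dimension $D$, existing analyses bound their bias by $n^{-\beta/D}$, and so reach the parametric rate only when $\beta\ge D/2$. The minimax threshold is $D/4$. We show that the bias is in fact $O(n^{-2\beta/D})$, up to a tail term. As a result, the weighted KL estimator, with no knowledge of $\beta$, is asymptotically efficient for every $\beta>D/4$ in every dimension. The density may be unbounded and may have unbounded support. Neither the smoothness threshold nor our tail threshold can be lowered for any estimator. For $\beta<D/4$, under a stronger tail condition, we construct an estimator from a fixed number of nearest neighbor distances that attains the minimax rate $n^{-4\beta/(4\beta+D)}$. Nearest neighbor distances therefore yield the minimax rate at every smoothness.

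## 1. Introduction

Estimates of entropy and mutual information are used in feature selection, independence testing, goodness-of-fit testing and independent component analysis. For continuous data, the most common estimators are built from $k$-nearest neighbor ($k$-NN) distances, following Kozachenko and Leonenko (1987).

We consider estimating $H(p)=-\int p\log p$ from $n$ IID samples of a density $p$ on $\mathbb R^D$. For $\beta$-Hölder densities bounded away from $0$ on a cube, the minimax root mean squared error is of order
$$n^{-\min\{1/2,\;4\beta/(4\beta+D)\}}.\tag{1}$$
Singh and Póczos (2016a) studied when the KL estimator attains this rate, and whether it can do so for densities that approach $0$ or $\infty$. Their bias bound has order $n^{-\beta/D}$, which matches (1) only for $\beta\ge D/2$. The same barrier appears in the efficiency theorem of Berrett, Samworth and Yuan (2019).

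The exponent $\beta/D$ describes the bias at a single point. We show that the pointwise biases cancel when they are integrated, and that this doubles the exponent.

Our **main contributions** are as follows. They involve a tail exponent $\theta\in(0,1)$, defined in Section 3, which can be taken arbitrarily close to $1$ for Gaussian and Student distributions.

1. We bound the bias of the weighted KL estimator by $O(n^{-2\beta/D}+n^{-\theta}\log^3n)$, for fixed $k$ and $\beta<\lfloor D/4\rfloor+1$.
2. We prove that this estimator is asymptotically efficient whenever $\beta>D/4$ and $\theta>1/2$. For $D\le3$, this holds for the original KL estimator.
3. We show that no estimator is uniformly $\sqrt n$-consistent if $\beta<D/4$ or $\theta<1/2$.
4. For $\beta<D/4$ and $\theta>D/(D+4\beta)$, we give a fixed-$k$ estimator that attains (1) with no logarithmic loss.

### Organization

Section 2 reviews earlier work, and Section 3 defines our classes of densities. Section 4 reduces the problem to local ones, and Section 5 proves the cancellation bounds. Section 6 recalls the weighted KL estimator, whose bias and variance are bounded in Sections 7 and 8. Section 9 treats $\beta<D/4$. Section 10 states the main theorem and proves the lower bounds.

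## 2. Related Work

### 2.1 The KL Estimator and Its Weighted Versions

Singh and Póczos (2016a,b) give bias bounds of order $n^{-\beta/D}$ for $\beta\le2$. Higher smoothness can be exploited by combining several values of $k$ (Sricharan, Wei and Hero, 2013) or several sample sizes (Delattre and Fournier, 2017).

The closest work is Berrett, Samworth and Yuan (2019). They introduced the weights used here and proved efficiency when $\beta>D/2$ and $p$ has a moment of order greater than $D$. Berrett and Samworth (2023) treat two-sample functionals. We know of no earlier proof that a $k$-NN entropy estimator is $\sqrt n$-consistent over a Hölder class with $\beta<D/2$.

### 2.2 Other Approaches to Estimating Entropy

**Densities bounded below.** The lower bound in (1) is due to Birgé and Massart (1995). The upper bounds correct a pilot density estimate by quadratic and cubic U-statistics (Birgé and Massart, 1995; Laurent, 1996; Kerkyacharian and Picard, 1996; Tchetgen et al., 2008). Section 9 borrows the idea of a cubic correction from this work.

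**Densities that may vanish.** Over Hölder balls with no lower bound on $p$, and for $\beta\le2$, the minimax rate is $n^{-\beta/(\beta+D)}+n^{-1/2}$ up to logarithms (Han et al., 2020). The KL estimator nearly attains it (Jiao, Gao and Han, 2018). That rate comes from regions where $p$ is very small, and it corresponds to our tail term (Remark 5).

### 2.3 Techniques

For kernel estimators of $\int p^2$, it is known that the bias has order $2\beta$ in the bandwidth, because convolution adds smoothness (Giné and Nickl, 2008). Theorem 9 proves a similar effect for a nonlinear statistic whose bandwidth depends on the unknown density. Our variance bound combines the Efron–Stein inequality, as in Biau and Devroye (2015), with the add-one cost of a Poisson process, as in Penrose and Yukich (2001). The tail lower bound uses moment matching, as in Wu and Yang (2016).

## 3. Setup and Assumptions

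Let $X,X_1,\dots,X_n$ be IID with law $P$ and density $p$. We write $B(x,r)$ for the open Euclidean ball and $c_D$ for the volume of $B(0,1)$. Let $\varepsilon_j(x)$ be the distance from $x$ to its $j$th nearest point in $\{X_1,\dots,X_n\}\setminus\{x\}$. The local average of a function $g$ is
$$g_r(x)=c_D^{-1}\int_{B(0,1)}g(x+rz)\,dz,\qquad r\in\mathbb R.$$

**Definition 1 (Hölder Norm).** Let $m=\lceil\beta\rceil-1$. For $g$ defined on a ball or on $\mathbb R^D$, let $[g]_\beta$ be the largest of the sup norms of its partial derivatives of orders $1,\dots,m$ and the $(\beta-m)$-Hölder constants of those of order $m$. Set $\|g\|_\beta=\|g\|_\infty+[g]_\beta$.

**Definition 2 (Smoothness Radius).** Let $\ell(x)$ be the supremum of those $r>0$ for which $p>0$ on $B(x,r)$ and $[\log p(x+r\,\cdot)]_\beta\le1$ on $B(0,1)$. Set $\ell(x)=0$ if there are none, and define
$$\gamma(x)=p(x)\ell(x)^D.$$

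Up to constants, $\gamma(x)$ is the probability of the largest ball about $x$ on which $p$ is well behaved.

**Definition 3 (Density Class).** For $\beta,\alpha,L>0$ and $\theta\in(0,1)$, the class $\mathcal P=\mathcal P(\beta,\theta,\alpha,L)$ consists of the densities satisfying
$$\mathbb P[\gamma(X)\le t]\le Lt^\theta\quad\text{for all }t>0,\qquad \mathbb E\big[\|X\|^\alpha+p(X)^\alpha\big]\le L.$$

The exponent $\alpha$ may be arbitrarily small. Lowering $\beta$ reduces $\ell$ by at most a constant factor, so the classes are nested in $\beta$, up to a change of $L$.

**Remark 4.** Every $\theta<1$ is allowed for:

- Gaussian densities, where $\ell(x)\ge c/(1+\|x\|)$, and their normalized products with $e^g$ for any $\|g\|_\beta<\infty$;
- Student densities, including the Cauchy, where $\ell(x)\ge c(1+\|x\|)$;
- univariate Gamma and Beta densities, including the unbounded ones.

In the classes of Berrett, Samworth and Yuan (2019), $p$ is bounded, and its derivatives and local Hölder constants exceed $p$ by a factor growing more slowly than any power of $1/p$. Thus $\ell\ge c_\epsilon p^\epsilon$ for each $\epsilon>0$. By (3) below, their classes are contained in ours for every $\theta<\alpha/(\alpha+D)$. Their condition $\alpha>D$ therefore gives $\theta>1/2$.

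**Remark 5.** A compactly supported density that is $\beta$-Hölder on $\mathbb R^D$, with $\beta\le1$, has $\ell\ge cp^{1/\beta}$. It lies in our class with $\theta=\beta/(\beta+D)$, the exponent of Han et al. (2020).

Below, $c,C>0$ may change from line to line. They depend only on $D$, the class parameters, and the weight constant $A$ of Section 6. We assume throughout that $n\ge C$.

## 4. Localization

We first control the logarithms that appear in the estimators. Let
$$\Lambda=\log n+\max_i|\log p(X_i)|+\max_{i\ne j}\big|\log\|X_i-X_j\|\big|.$$

**Lemma 6.** For $p\in\mathcal P$, we have $\mathbb P[|\log p(X)|>u]\le Ce^{-cu}$. For every event $E$ and $s\in\{1,2\}$,
$$\mathbb E[\Lambda^s1_E]\le C(\mathbb P[E]+1/n)\log^sn.\tag{2}$$

*Proof.* Markov's inequality bounds the upper tails of $p(X)$ and $\|X_1-X_2\|$. For the lower tails,
$$\mathbb P[p(X)\le t]\le\inf_R\,(c_DR^Dt+LR^{-\alpha})\le Ct^{\alpha/(\alpha+D)},\tag{3}$$
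and $P(B(x,r))\le\inf_\lambda(\lambda c_Dr^D+L\lambda^{-\alpha})\le Cr^c$. A union bound gives $\mathbb P[\Lambda>C\log n+u]\le e^{-cu}$, which implies (2). ∎

The condition in Definition 2 passes from a ball to every ball inside it. Hence $\ell$ is $1$-Lipschitz. Also,
$$|\log p(y)-\log p(x)|\le C\big(\|y-x\|/\ell(x)\big)^{\beta\wedge1},\qquad y\in B(x,\ell(x)).\tag{4}$$
It follows that $\gamma\le C$, and that $\gamma\asymp\gamma(x)$ on $B(x,\ell(x)/2)$.

**Lemma 7.** There are points $x_a$, with $\ell_a=\ell(x_a)$ and $\gamma_a=\gamma(x_a)$, and smooth functions $\chi_a\ge0$ summing to $1$ on $\{\ell>0\}$, with the following properties. The function $\bar\chi_a=\chi_a(x_a+\ell_a\,\cdot)$ is supported in $B(0,1/8)$, and $\|\bar\chi_a\|_\beta\le C$. Moreover,
$$\sum_{a:\gamma_a\le t}\gamma_a\le Ct^\theta,\qquad|\log p(x_a)|\le C\log(2+1/\gamma_a).\tag{5}$$

*Proof.* We use Whitney's construction. Take a maximal disjoint family of balls $B(x_a,\ell_a/100)$ with $\ell_a>0$. Since $\ell$ is $1$-Lipschitz, the balls $B(x_a,\ell_a/16)$ cover $\{\ell>0\}$. The balls $B(x_a,\ell_a/2)$ have bounded overlap, and those that meet have comparable radii. Normalizing smooth bumps on this cover gives the $\chi_a$.

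The ball $B(x_a,\ell_a/2)$ has mass at least $c\gamma_a$. On it, $\gamma\le C\gamma_a$ and $|\log p|\ge|\log p(x_a)|-C$. Definition 3 and Lemma 6 now give (5). ∎

Summing (5) over dyadic ranges shows that $\sum_a\gamma_a^{1-s}\le C$ for each fixed $s\in[0,\theta)$.

Given a threshold $t$, call $a$ *good* if $\gamma_a\ge t$, and put $\chi=\sum_{a\text{ good}}\chi_a$. Then $\chi(x)<1$ implies $\gamma(x)\le Ct$.

Fix a smooth cutoff $\eta$ that equals $1$ on $B(0,1/2)$ and is supported in $B(0,3/4)$. The *local model* at $a$ is
$$q(y)=\exp\Big\{\eta(y)\log\frac{p(x_a+\ell_ay)}{p(x_a)}\Big\},$$
with $q=1$ outside the support of $\eta$. It satisfies $\|\log q\|_\beta\le C$ on $\mathbb R^D$, and
$$P\big(B(x_a+\ell_ay,\ell_ar)\big)=c_D\gamma_ar^Dq_r(y)\qquad(\|y\|\le1/8,\ 0<r\le1/4).\tag{6}$$

## 5. Second-Order Bounds for Local Averages

We use the following standard facts. Convolution with a finite measure is a bounded operator for $\|\cdot\|_\beta$. If $\|g\|_\beta\le C$, then $\|G\circ g\|_\beta$ is at most a constant times the $C^{\lceil\beta\rceil}$ norm of $G$ on the range of $g$. Products satisfy
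$$\|fg\|_\beta\le C\big(\|f\|_\infty\|g\|_\beta+\|f\|_\beta\|g\|_\infty\big).\tag{7}$$

Let $g=\sum_{j\ge0}\Delta_jg$ be a Littlewood–Paley decomposition (Bahouri, Chemin and Danchin, 2011, Chapter 2). The spectrum of $\Delta_jg$ lies in $\{\|\xi\|\le2^{j+1}\}$, and also in $\{\|\xi\|\ge2^{j-1}\}$ if $j\ge1$. For $\phi$ supported in $B(0,1)$ and each fixed $l\ge0$,
$$\|\nabla^l\Delta_jg\|_\infty\le C2^{j(l-\beta)}\|g\|_\beta,\qquad\|\Delta_j\phi\|_{L^1}\le C2^{-j\beta}\|\phi\|_\beta.\tag{8}$$

We begin with the linear case, which is needed in Section 9. Fix a bounded $K:[0,\infty)\to\mathbb R$ that vanishes on $[1,\infty)$ and satisfies $\int K(\|z\|)\pi(z)\,dz=c_D\pi(0)$ for all polynomials $\pi$ of degree at most $D$. A suitable polynomial on $[0,1)$ has this property. Put
$$q^K_r(y)=c_D^{-1}\int K(\|z\|)q(y+rz)\,dz.$$

**Lemma 8.** If $2\beta<D+1$ and $\phi$ is supported in $B(0,1)$, then
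$$\|q-q_r^K\|_\infty\le Cr^\beta\|q\|_\beta,\qquad\Big|\int\phi\,(q-q_r^K)\Big|\le Cr^{2\beta}\|\phi\|_\beta\|q\|_\beta.$$

*Proof.* By Taylor's theorem and (8), the function $\Delta_jq-(\Delta_jq)^K_r$ is bounded by $C2^{-j\beta}\min\{1,(2^jr)^{D+1}\}\|q\|_\beta$. It is orthogonal to $\Delta_i\phi$ unless $|i-j|\le2$. Summing over $j$ gives both bounds. ∎

The next result is the source of the improved exponent for the KL estimator.

**Theorem 9.** Let $J\ge0$ be an integer and $0<\beta<J+1$. There is an integer $M=M(\beta)$ for which the following holds. Suppose $F\in C^M(0,\infty)$ tends to $0$ at infinity, and
$$|s^mF^{(m)}(s)|\le se^{-cs}\quad(1\le m\le M),\qquad\int_0^\infty s^{2l/D}F(s)\frac{ds}s=0\quad(1\le l\le J).$$
Suppose $\|\log q\|_\beta\le C$, and that $\phi$ is supported in $B(0,1)$ with $\|\phi\|_\beta\le C$. Then, for $0<h\le1$,
$$\left|\int\phi(y)\int_0^\infty\Big[F\big(u^Dq_{hu}(y)\big)-F\big(u^Dq(y)\big)\Big]\frac{du}u\,dy\right|\le Ch^{2\beta}.$$

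*Proof.* Write $\kappa(u)=u^De^{-cu^D}$ and $F_m(s)=s^mF^{(m)}(s)/m!$. Choose an integer $N$ with $N(\beta\wedge1)\ge2\beta$, and take $M=N+\lceil\beta\rceil$.

Both $q$ and $q_r$ lie in $[1/C,C]$, and $|q_r-q|^N\le Cr^{2\beta}$. By Taylor's theorem, the bracket equals
$$\sum_{m=1}^{N-1}F_m(u^Dq)\,q^{-m}(q_{hu}-q)^m+O\big(\kappa(u)(hu)^{2\beta}\big).$$
The remainder contributes $O(h^{2\beta})$.

Fix $m$, and let $\phi^{(u)}=\phi\,q^{-m}F_m(u^Dq)$. Then
$$\|\phi^{(u)}\|_\beta\le C\kappa(u),\qquad\int_0^\infty u^{2l}\phi^{(u)}(y)\frac{du}u=0\quad(1\le l\le J).\tag{9}$$
The first bound follows by composing $z\mapsto F_m(u^De^z)$ with $\log q$. For the second, substitute $s=u^Dq(y)$ and integrate by parts $m$ times.

For $g$ supported in $B(0,1)$, we have $\int g(q_r-q)^m=\sum_{j\ge0}\Psi_j(g,r)$, where
$$\Psi_j(g,r)=\sum_{\max(j_0,\dots,j_m)=j}\int\Delta_{j_0}g\,\prod_{i=1}^m\big[(\Delta_{j_i}q)_r-\Delta_{j_i}q\big].$$
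The expansion converges absolutely by (8). A term vanishes unless its *second* largest index is at least $j-C$, since otherwise the spectrum of the integrand excludes $0$. Each surviving term therefore has two factors of size $O(2^{-j\beta})$, and the other indices contribute convergent geometric sums. By (8),
$$|\partial_r^l\Psi_j(g,r)|\le C2^{j(l-2\beta)}\|g\|_\beta\qquad(r\in\mathbb R,\ 0\le l\le2J+2).\tag{10}$$

The function $\Psi_j(g,\cdot)$ is even and vanishes at $0$. Hence
$$\Psi_j(g,r)=\sum_{l=1}^Jr^{2l}\int g\,v_{j,l}+O\big(2^{-2j\beta}(2^jr)^{2J+2}\|g\|_\beta\big),$$
where the bounded functions $v_{j,l}$ depend on neither $g$ nor $r$.

Set $g=\phi^{(u)}$ and $r=hu$, and integrate against $du/u$. The polynomial part vanishes by (9). Combining the remainder bound with the case $l=0$ of (10) gives
$$\Big|\int_0^\infty\Psi_j(\phi^{(u)},hu)\frac{du}u\Big|\le C2^{-2j\beta}\min\{1,(2^jh)^{2J+2}\}.$$
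Since $0<\beta<J+1$, the sum over $j$ is $O(h^{2\beta})$. ∎

## 6. The Weighted KL Estimator

With $\psi$ the digamma function, the KL estimator is
$$\hat H_j=\psi(n)-\psi(j)+\frac1n\sum_{i=1}^n\log\big(c_D\varepsilon_j(X_i)^D\big).$$
From now on, $J=\lfloor D/4\rfloor$. Fix an integer $A\ge1$. We call weights $(w_j)_{k\le j\le Ak}$ *admissible* if
$$\sum_jw_j=1,\qquad\sum_j|w_j|\le A,\qquad\sum_jw_j\frac{\Gamma(j+2l/D)}{\Gamma(j)}=0\quad(1\le l\le J).$$
The weighted estimator is $\hat H^w=\sum_jw_j\hat H_j$.

If $D\le3$, the single weight $w_k=1$ is admissible. In general, one may use weights supported on $k,2k,\dots,(J+1)k$. After the $l$th equation is divided by $k^{2l/D}$, the system converges to an invertible Vandermonde system as $k\to\infty$. Thus admissible weights exist, with $A=A(D)$, for all $k\ge k_0(D)$.

We compare $\hat H^w$ with the oracle
$$H_n^*=-\frac1n\sum_{i=1}^n\log p(X_i).$$
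An estimator $\hat H$ is *efficient* if $n\,\mathbb E(\hat H-H_n^*)^2\to0$. Its asymptotic variance is then $\operatorname{Var}\log p(X)$, the local asymptotic minimax bound (Berrett, Samworth and Yuan, 2019).

Assume $k\le\sqrt n$. Let $T_j\sim\mathrm{Beta}(j,n-j)$, and put $W(t)=\sum_jw_j\mathbb P[T_j>t]$. Since $\mathbb ET_j^s=\Gamma(j+s)\Gamma(n)/(\Gamma(j)\Gamma(n+s))$, admissibility gives
$$\int_0^\infty t^{2l/D}W(t)\frac{dt}t=0\qquad(1\le l\le J).\tag{11}$$
For $t\le1$, we have $\mathbb P[T_j>t]=\mathbb P[\mathrm{Bin}(n-1,t)<j]$. The $m$th derivative of this function is at most $(2n)^m\mathbb P[\mathrm{Bin}(n-1-m,t)<j]$ in absolute value. A Chernoff bound with parameter $1/k$ gives
$$\Big|\frac{d^m}{dt^m}\mathbb P[T_j>t]\Big|\le Cn^me^{-cnt/k}\qquad(j\le Ak,\ 0\le m\le M).\tag{12}$$
The function vanishes to order $n-j$ at $t=1$, so (12) holds for all $t>0$.

## 7. Bias Bound

**Theorem 10.** Let $0<\beta<J+1$ and $k\le\sqrt n$. For admissible weights and $p\in\mathcal P$,
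$$|\mathbb E\hat H^w-H(p)|\le Ck^C\big(n^{-2\beta/D}+n^{-\theta}\log^3n\big).$$

*Proof.* The bias equals $\int pb$, where $b(x)=\mathbb E[\zeta\mid X_1=x]$ and
$$\zeta=\sum_jw_j\big\{\log\big(c_Dp(X_1)\varepsilon_j(X_1)^D\big)+\psi(n)-\psi(j)\big\}.$$
Given $X_1=x$, the event $\varepsilon_j(X_1)>r$ has probability $\mathbb P[T_j>P(B(x,r))]$. Also, $\mathbb E\log T_j=\psi(j)-\psi(n)$. Apply the identity
$$\mathbb E\log R-\mathbb E\log R'=\int_0^\infty\big(\mathbb P[R>r]-\mathbb P[R'>r]\big)\frac{dr}r$$
with $R=\varepsilon_j(X_1)$ and $R'=(T_j/(c_Dp(x)))^{1/D}$. This yields
$$b(x)=D\int_0^\infty\big[W\big(P(B(x,r))\big)-W\big(c_Dr^Dp(x)\big)\big]\frac{dr}r.\tag{13}$$

Use the threshold $t=k\log^2n/n$. Since $|\zeta|\le C\Lambda$, Lemma 6 gives
$$\Big|\int(1-\chi)pb\Big|\le Ct^\theta\log n\le Ckn^{-\theta}\log^3n.$$

For good $a$ and $x\in\operatorname{supp}\chi_a$, we replace the ball probability in (13) by that of the local model. By (6), this changes only the part of the integral with $r>\ell_a/4$. There,
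$$\int_{\ell_a/4}^\infty|W(P(B(x,r)))|\frac{dr}r\le A\,\mathbb E\Big[\log_+\frac{4\varepsilon_{Ak}(X_1)}{\ell_a}\,\Big|\,X_1=x\Big]\le C\,\mathbb E[\Lambda1_E\mid X_1=x],$$
where $E=\{P(B(X_1,\varepsilon_{Ak}(X_1)))\ge ct\}$. Here we used $\ell_a^D\ge ct/p(x)$. By (12), $\mathbb P[E]\le Ce^{-c\log^2n}$, and the corresponding integral for the local model obeys the same bound. By Lemma 6, the replacement changes $\int\chi pb$ by at most $C\log n/n$.

Let $h_a=(k/(n\gamma_a))^{1/D}\le1$ and $F(s)=W(c_Dks/n)$. After the replacement, the contribution of $a$ is
$$D\gamma_a\int\bar\chi_aq\int_0^\infty\big[F(u^Dq_{h_au})-F(u^Dq)\big]\frac{du}u\,dy.$$
By (11) and (12), Theorem 9 applies to $F/(Ck^M)$. The contribution is therefore at most $Ck^M\gamma_ah_a^{2\beta}$ in absolute value.

If $2\beta/D<\theta$, then (5) gives $\sum_a\gamma_ah_a^{2\beta}\le C(k/n)^{2\beta/D}$. Otherwise $h_a^{2\beta}\le h_a^{D\theta}$, and each of the $O(\log n)$ dyadic ranges of good $\gamma_a$ contributes at most $C(k/n)^\theta$. ∎

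## 8. Variance Bound

### 8.1 The Cost of Adding a Point

For a locally finite set $\Pi\subset\mathbb R^D$, let $\varepsilon(u,\Pi)$ be the distance from $u$ to its $k$th nearest point of $\Pi\setminus\{u\}$. Define the scale-invariant quantity
$$\Sigma_k(\Pi)=D\sum_{u\in\Pi}\log\frac{\varepsilon(u,\Pi)}{\varepsilon(u,\Pi\cup\{0\})}.$$

**Lemma 11.** If $\Pi$ is a unit-rate Poisson process, then $\mathbb E(\Sigma_k(\Pi)-1)^2$ is finite for every $k$ and tends to $0$ as $k\to\infty$.

*Proof.* Put $r_s=(s/c_D)^{1/D}$. The contribution of $u$ to $\Sigma_k$ is
$$\int_{c_D\|u\|^D}^\infty1\{B(u,r_s)\text{ contains exactly }k-1\text{ points of }\Pi\setminus\{u\}\}\,\frac{ds}s.$$
The Mecke formula (Last and Penrose, 2017, Chapter 4) gives
$$\mathbb E\Sigma_k=\int_0^\infty\frac{s^{k-1}e^{-s}}{(k-1)!}\,ds=1.$$
Likewise, the diagonal terms of $\Sigma_k^2$ have total expectation
$$2\iint_{s<s'}\frac{s^{k-1}e^{-s'}}{(k-1)!}\,\frac{ds\,ds'}{s'}=\frac2k.$$

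For the off-diagonal terms, apply the two-point Mecke formula and substitute $u=r_sz$ and $u'=r_{s'}z'$. Their total expectation is the average, over independent uniform $z,z'\in B(0,1)$, of
$$I_k(z,z')=\iint\mathbb P\big[N_z(s)=k-1-e,\ N_{z'}(s')=k-1-e'\big]\,ds\,ds'.$$
Here $N_z(s)=|\Pi\cap r_sB(z,1)|$. The numbers $e,e'\in\{0,1\}$ record whether each center lies in the other ball, and are determined by $(s,s',z,z')$.

The sets $r_sB(z,1)$ increase with $s$ and have volume $s$. Thus $N_z$ is a unit-rate Poisson counting process. Let $S$ and $S'$ be the times that $N_z$ and $N_{z'}$ spend in $\{k-2,k-1\}$. Each is a sum of at most two independent standard exponentials, so $I_k\le\mathbb E[SS']\le6$.

Let $S_R$ be the part of $S$ spent at times with $|s-k|>R\sqrt k$. Chebyshev's inequality for the Gamma distribution gives $\mathbb ES_R\le C/R^2$. These times contribute at most
$$\mathbb E[S_RS']\le(\mathbb ES_R)^{1/2}\big(\mathbb E[SS'^2]\big)^{1/2}\le C/R$$
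to $I_k$. The same holds for $s'$.

Now fix $z\ne z'$, and write $s=k+\sigma\sqrt k$ and $s'=k+\sigma'\sqrt k$ with $|\sigma|,|\sigma'|\le R$. The two counts are $Y_0+Y$ and $Y_0+Y'$, for independent Poisson variables $Y_0,Y,Y'$. Their means are asymptotic to $\omega k$, $(1-\omega)k$ and $(1-\omega)k$, where $\omega\in(0,1)$ is the relative overlap of $B(z,1)$ and $B(z',1)$.

Condition on $Y_0$, apply the local limit theorem to $Y$ and $Y'$, and then apply the central limit theorem to $Y_0$. It follows that $k$ times the integrand of $I_k$ converges boundedly to a bivariate normal density in $(\sigma,\sigma')$. Hence $\limsup_kI_k\le1+C/R$ for every $R$. The reverse Fatou lemma gives $\limsup_k\mathbb E\Sigma_k^2\le1$. ∎

### 8.2 Bound on the Variance of the KL Estimator

**Theorem 12.** There are finite numbers $\tau_k\to0$, depending only on $k$ and $D$, such that for every $\beta>0$, $p\in\mathcal P$ and $k\le n-2$,
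$$\sqrt{n\operatorname{Var}(\hat H_k-H_n^*)}\le\tau_k+Ck^Cn^{-c}.$$

*Proof.* Let $R_n=n(\hat H_k-H_n^*)$, and define $R_{n-1}$ in the same way from the first $n-1$ samples. By the Efron–Stein inequality, the left side is at most $\|R_n-R_{n-1}\|_{L^2}$.

Let $\Pi_n=\{(np(X_n))^{1/D}(X_i-X_n):i<n\}$. Since $(n-1)(\psi(n)-\psi(n-1))=1$,
$$R_n-R_{n-1}=\log\big(c_D\varepsilon(0,\Pi_n)^D\big)-\psi(k)+1-\Sigma_k(\Pi_n)+\psi(n)-\log n.\tag{14}$$
By Stone's lemma, a sample is among the $k$ nearest neighbors of at most $Ck$ others (see Biau and Devroye, 2015). Hence (14) is at most $Ck\Lambda$ in absolute value. This proves the theorem when $k>n^{1/4}$, so assume $k\le n^{1/4}$.

Set $\rho^D=k\log^2n$. Except with probability $Ln^{-\theta/2}$, we have $\gamma(X_n)\ge n^{-1/2}$. Given such an $X_n$, (4) shows that $\Pi_n$ has intensity $1+O((\rho^D/\sqrt n)^{(\beta\wedge1)/D})$ on $B(0,2\rho)$. Poisson approximation of the binomial count in this ball has total variation error $O(\rho^{2D}/n)$. We can therefore couple $\Pi_n$ with a unit-rate Poisson process $\Pi$ so that they agree on $B(0,2\rho)$, except with probability $Ck^Cn^{-c}$.

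Consider the event that every ball $B(u,\rho)$ with $\|u\|\le\rho$ contains more than $k$ points of $\Pi$. Each such ball contains one of $C$ fixed balls of radius $\rho/2$. So the event fails with probability at most $Ce^{-c\log^2n}$.

Suppose this event holds and the coupling succeeds. The $k$-NN distances of points with $\|u\|\le\rho$ are then the same for $\Pi$ and $\Pi_n$. Points with $\|u\|>\rho$ contribute nothing to either $\Sigma_k$, because $B(u,\|u\|)\supset B(\rho u/\|u\|,\rho)$. We may thus replace $\Pi_n$ by $\Pi$ in (14).

The variable $c_D\varepsilon(0,\Pi)^D$ is $\mathrm{Gamma}(k,1)$, so its logarithm has mean $\psi(k)$ and variance $\psi'(k)$. Take
$$\tau_k=\sqrt{\psi'(k)}+\|\Sigma_k(\Pi)-1\|_{L^2},$$
and use Lemma 6 on the exceptional events. ∎

## 9. A $k$-NN Estimator for Low Smoothness

Suppose now that $\beta<D/4$. To attain (1), we use distances much smaller than $\varepsilon_k(x)$. Given $\varepsilon_k(x)=r$, the $k-1$ nearer samples are, up to order, IID from $P$ conditioned on $B(x,r)$. They therefore give unbiased estimates of polynomials in ratios of local averages.

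Set
$$k=D+8,\qquad V=n^{\frac{D-4\beta}{D+4\beta}},\qquad\delta_0=1,\quad\delta_1=V^{-1/D},\quad\delta_2=\sqrt{\delta_1}.$$
Let $\Theta$ be the Taylor polynomial of degree $k-1$ of $u\log u$ at $1$, and define
$$Q(u_0,u_1,u_2)=\Theta(u_0)+\Theta'(u_0)(u_1-u_0)+\tfrac12\Theta''(u_0)(u_1-u_0)^2+\tfrac16\Theta'''(u_0)(u_2-u_0)^3.$$

For $x\in\mathbb R^D$, write $\varepsilon=\varepsilon_k(x)$ and $Z_{i,j}=\delta_i^{-D}K(\varepsilon_j(x)/(\delta_i\varepsilon))$. Form $\hat Q$ by replacing each monomial $u_{i_1}\cdots u_{i_m}$ of $Q$ with the average of $Z_{i_1,j_1}\cdots Z_{i_m,j_m}$ over distinct $j_1,\dots,j_m<k$. Form $\hat u_1$ from $u_1$ in the same way. With $\lambda(r)=\log(c_Dr^D)+\psi(n)-\psi(k-1)$, our estimator is
$$\tilde H=\int\Phi(x)\,dx,\qquad\Phi(x)=\frac{k-1}{nc_D\varepsilon^D}\big\{\hat u_1\lambda(\varepsilon)-\hat Q\big\}\,1\{|\log\varepsilon|\le\log^2n\}.$$

**Theorem 13.** If $\beta<D/4$ and $\theta>D/(D+4\beta)$, then for all $p\in\mathcal P$,
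$$\mathbb E(\tilde H-H(p))^2\le Cn^{-8\beta/(4\beta+D)}.$$

*Proof.* Put $\nu=4\beta/(4\beta+D)$. Then $\nu<1/2<\theta$, and
$$(nV)^{-2\beta/D}=\sqrt{V/n}=n^{-\nu}.$$
Let $\mathcal S$ consist of the pairs $(1,1)$, $(\delta_1,1)$, $(\delta_1,2)$, $(\delta_2,1)$, $(\delta_2,2)$ and $(\delta_2,3)$. Each $(\delta,m)\in\mathcal S$ satisfies $\delta^{-D(m-1)}\le V$. No monomial of $Q$ contains both $u_1$ and $u_2$, so
$$|\Phi(x)|\le\frac{C(1+|\lambda(\varepsilon)|)}{n\varepsilon^D}\sum_{(\delta,m)\in\mathcal S}\delta^{-Dm}\,1\{\varepsilon_m(x)\le\delta\varepsilon\}.\tag{15}$$

*Step 1: Localization.* Use the threshold $t=\log^3n/n$, and set
$$H^\circ=\sum_{a\text{ good}}\int\chi_a\Phi\,1\{\varepsilon\le\ell_a/4\}.$$

Split the permitted values of $\varepsilon$ into $O(\log^2n)$ dyadic ranges $(R/2,R]$. On the Voronoi cell of $X_i$, the indicator in (15) forces $\|x-X_i\|\le\delta R$. Hence the integral of $|\Phi|$ over any one Voronoi cell is at most $CV\log^4n/n$.

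Let $G$ be the event that every ball of mass at least $\log^2n/n$ contains at least $k$ samples. The relative Vapnik–Chervonenkis inequality for balls (Boucheron, Bousquet and Lugosi, 2005) gives $\mathbb P[G^c]\le n^Ce^{-c\log^2n}$. On $G$, the indicators in $H^\circ$ equal $1$, so $\tilde H-H^\circ=\int(1-\chi)\Phi$.

Suppose that $G$ holds, that $\chi(x)<1$, and that $X_i$ is the sample nearest to $x$. We claim that $\gamma(X_i)\le Ct$.

- If $\varepsilon<\ell(X_i)/2$, then $\gamma(X_i)\le C\gamma(x)\le Ct$.
- Otherwise, $B(x,\varepsilon)\cap B(X_i,\ell(X_i))$ contains a ball of radius $\ell(X_i)/2$. Then $c\gamma(X_i)\le P(B(x,\varepsilon))\le t$.

The fraction of samples with $\gamma(X_i)\le Ct$ has $L^2$ norm $O(t^\theta)$. Using the bound for each Voronoi cell, both on $G$ and on $G^c$, we obtain
$$\|\tilde H-H^\circ\|_{L^2}\le CVt^\theta\log^4n=o(n^{-\nu}).$$
The last step uses $\theta>D/(D+4\beta)$.

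*Step 2: Bias.* Fix a good $a$ and $x\in\operatorname{supp}\chi_a$. Put
$$U=\frac{p(x)}{p_\varepsilon(x)},\qquad U_i=\frac{p^K_{\delta_i\varepsilon}(x)}{p_\varepsilon(x)},\qquad T=P(B(x,\varepsilon)).$$
Given $\varepsilon$, the braces in $\Phi$ have mean $U_1\lambda(\varepsilon)-Q(U_0,U_1,U_2)$. We compare this with $U\lambda(\varepsilon)-U\log U$, for which
$$\frac{k-1}{nc_D\varepsilon^D}\{U\lambda(\varepsilon)-U\log U\}=p(x)\frac{k-1}{nT}\{\log T+\psi(n)-\psi(k-1)-\log p(x)\}.\tag{16}$$

Here $T\sim\mathrm{Beta}(k,n+1-k)$. Multiplying its density by $(k-1)/(nT)$ gives the density $\beta_*$ of $T_{k-1}$. Thus (16) has mean exactly $-p(x)\log p(x)$.

By (5), $|\log p(x)|$ and $|\log\ell_a|$ are $O(\log n)$. The indicators in $\Phi$ and $H^\circ$ therefore discard only values of $T$ outside $[n^{-5},ct]$. This changes the mean of (16) by $O(p(x)/n)$. Lemma 6 also gives $|\int(1-\chi)p\log p|\le Ct^\theta\log n$.

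It remains to bound the effect of the difference
$$\mathcal E=(U_1-U)\lambda(\varepsilon)+U\log U-Q(U_0,U_1,U_2).$$
Write $x=x_a+\ell_ay$ and $\varepsilon=\ell_ar$, and let $h=(n\gamma_a)^{-1/D}$. The contribution of $a$ is at most
$$\gamma_a\int_0^{1/4}\Big|\int\omega^{(r)}\mathcal E\,dy\Big|\frac{dr}r,\qquad\omega^{(r)}=D\,\bar\chi_a\,q_r^\circ\,T\beta_*(T).\tag{17}$$
Here $q_r^\circ(y)$ is the average of $q$ over the sphere of radius $r$ about $y$, and $T=c_D(r/h)^Dq_r/n$. By (12), $\|\omega^{(r)}\|_\beta\le C\kappa(r/h)$, with $\kappa$ as in Theorem 9.

Extend $U$ and $U_i$ to all $y\in\mathbb R^D$ as $q/q_r$ and $q^K_{\delta_ir}/q_r$. These functions, and $1/q_r$, have bounded $\|\cdot\|_\beta$ norms. Also, $|U-1|\le Cr^{\beta\wedge1}$, and $|U-U_i|\le Cr^\beta$ by Lemma 8. Our choice of $k$ gives $U\log U=\Theta(U)+O(r^{4\beta})$. Expanding $\Theta$ about $U_0$ yields
$$\mathcal E=(U-U_1)A_1+(U-U_2)A_2+O(r^{4\beta}),$$
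where
$$A_1=-\lambda(\ell_ar)+\Theta'(U_0)+\tfrac12\Theta''(U_0)(U+U_1-2U_0),$$
$$A_2=\tfrac16\Theta'''(U_0)\big[(U-U_0)^2+(U-U_0)(U_2-U_0)+(U_2-U_0)^2\big].$$

By (5), $\|A_1\|_\beta\le C(\log(2+1/\gamma_a)+|\log(r/h)|)$. By (7), $\|A_2\|_\beta\le Cr^\beta$. Apply Lemma 8 with $\phi=\omega^{(r)}A_i/q_r$ and radius $\delta_ir$. This bounds (17) by
$$C\gamma_a\big[\log(2+1/\gamma_a)\,(\delta_1h)^{2\beta}+h^\beta(\delta_2h)^{2\beta}+h^{4\beta}\big].$$

The middle term is the geometric mean of $(\delta_1h)^{2\beta}$ and $h^{4\beta}$. For the other two terms, we have
$$(\delta_1h)^{2\beta}=n^{-\nu}\gamma_a^{-2\beta/D},\qquad h^{4\beta}\le n^{-\nu}\gamma_a^{-\nu}.$$
Both $2\beta/D$ and $\nu$ are less than $\theta$. Summing over good $a$ with (5) gives $|\mathbb EH^\circ-H(p)|\le Cn^{-\nu}$.

*Step 3: Variance.* Let $\mathcal D$ be the change in $H^\circ$ when $X_n$ is deleted, with all constants in the definition held fixed. By the Efron–Stein inequality, it suffices to show that $\mathbb E\mathcal D^2\le CV/n^2$.

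Condition on $X_n=y$. The integrand changes at $x$ only if $\|x-y\|$ is at most the $k$-NN distance of $x$. We bound the old and new integrands separately on this set. In either case, let $\varepsilon$ be the corresponding $k$-NN distance.

If the integrand is nonzero, then $\|x-y\|\le\varepsilon\le\ell_a/4$ and $\|x-x_a\|\le\ell_a/8$ for some $a$. Hence $\ell(y)\ge5\ell_a/8$, and the closed ball $\bar B(x,\varepsilon)$ lies in $B(y,\ell(y))$. Rescale lengths by $(np(y))^{1/D}$, and call the image of the latter ball $B_y$. By (4), the other samples have intensity between $c$ and $C$ on $B_y$.

For $R\in2^{\mathbb Z}$, let $E_R$ be the event that some such $x$ has rescaled radius in $(R/2,R]$. Let $N_{R,\delta,m}$ count the $m$-element sets of samples in $\bar B(y,2R)\cap B_y$ that have diameter at most $2\delta R$. Integrating (15), we bound each of the two integrals by
$$\frac Cn\sum_R\big(1+|\log R|+|\log p(y)|\big)\sum_{(\delta,m)\in\mathcal S}\delta^{-D(m-1)}N_{R,\delta,m}1_{E_R}.\tag{18}$$

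Expand $N_{R,\delta,m}^2$ as a sum over pairs of sets. Keeping the diameter restriction on the first set only, we see that the expected number of pairs is at most $C\delta^{D(m-1)}(1+R^D)^6$.

A pair involves at most six samples besides $X_n$. Condition on their positions. The event $E_R$ then requires two things of the remaining samples:

- At least one lies in $\bar B(y,2R)\cap B_y$, because $k\ge8$. This has probability at most $CR^D$.
- One of at most $C$ fixed balls of radius $R/4$ inside $B_y$ contains fewer than $k$ of them. This has probability at most $Ce^{-cR^D}$.

Therefore
$$\mathbb E\big[N_{R,\delta,m}^21_{E_R}\mid X_n=y\big]\le C\delta^{D(m-1)}R^De^{-cR^D}.$$
By Minkowski's inequality and $\delta^{-D(m-1)}\le V$, the conditional $L^2$ norm of (18) is at most $C(1+|\log p(y)|)\sqrt V/n$. Lemma 6 bounds $\mathbb E\log^2p(X)$, which completes the proof. ∎

## 10. Bounds on the Mean Squared Error

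We now collect the upper bounds and show that they are optimal. For an estimator $\hat H$, write
$$\mathcal R(\hat H)=\sup_{p\in\mathcal P}\big(\mathbb E(\hat H-H(p))^2\big)^{1/2}.$$

**Theorem 14 (Main Theorem).** Let $D\ge1$, and let $\hat H^w$ use admissible weights.

1. Suppose $\beta>D/4$ and $\theta>1/2$. If $k\to\infty$ with $k=n^{o(1)}$, for example $k=\lceil\log n\rceil$, then
$$\sup_{p\in\mathcal P}n\,\mathbb E(\hat H^w-H_n^*)^2\to0.$$
In particular, $\sqrt n(\hat H^w-H(p))$ converges in law to $N(0,\operatorname{Var}\log p(X))$.
2. If $\beta\ge D/4$, $\theta>1/2$ and $k$ is fixed, then $\mathcal R(\hat H^w)=O(n^{-1/2})$.
3. If $\beta<D/4$ and $\theta>D/(D+4\beta)$, then $\mathcal R(\tilde H)=O(n^{-4\beta/(4\beta+D)})$.
4. If $L\ge L_0(D,\beta,\theta,\alpha)$, then for every $\epsilon>0$ and all large $n$,
$$\inf_{\hat H}\mathcal R(\hat H)\ge c\big(n^{-1/2}+n^{-4\beta/(4\beta+D)}\big)+c_\epsilon n^{-\theta-\epsilon}.$$

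Thus, for every $\beta>0$, every $\theta>\max\{1/2,D/(D+4\beta)\}$ and $L\ge L_0$, the minimax rate over $\mathcal P$ is (1), and a fixed number of nearest neighbor distances attains it.

*Proof.* For parts 1 and 2, the nesting of the classes lets us assume $\beta<J+1$, since $J+1>D/4$. Theorem 10 bounds the mean of $\hat H^w-H_n^*$. Theorem 12 bounds $\sqrt n$ times its standard deviation by $A\sup_{j\ge k}\tau_j+Ck^Cn^{-c}$. Lemma 6 gives $\operatorname{Var}H_n^*\le C/n$. Together these prove both parts. Part 3 is Theorem 13.

We prove the three lower bounds of part 4 separately. In each case we construct two mixtures whose sample laws are bounded away from total variation distance $1$. By Le Cam's method, the risk is then at least a constant times the gap between their entropies.

*Smoothness.* This is the construction of Birgé and Massart (1995). Let $p_0$ be a smooth positive density that is constant on $[0,1]^D$ and has Gaussian tails. Let $\phi\ne0$ be smooth and supported in $(0,1)^D$, with $\int\phi=0$ and $|\phi|\le1/2$. For $1/h\in\mathbb N$ and signs $\sigma_j$, put
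$$p_\sigma(x)=p_0(x)\Big(1+h^\beta\sum_{j\in\{0,\dots,1/h-1\}^D}\sigma_j\phi(x/h-j)\Big).$$
Since $\|\log(p_\sigma/p_0)\|_\beta\le C$, these densities lie in $\mathcal P$ for large $L$. They satisfy $H(p_0)-H(p_\sigma)\ge ch^{2\beta}$.

Let $\sigma,\sigma'$ be independent uniform sign vectors. The $\chi^2$ divergence of the mixture of the $p_\sigma^{\otimes n}$ from $p_0^{\otimes n}$ is
$$\mathbb E\Big(1+ch^{2\beta+D}\sum_j\sigma_j\sigma_j'\Big)^n-1\le\exp(Cn^2h^{4\beta+D})-1.$$
Taking $h$ to be a small multiple of $n^{-2/(4\beta+D)}$ gives the bound $n^{-4\beta/(4\beta+D)}$.

*Parametric term.* Compare $p_0(1+s\phi)$ at $s=1/2$ and at $s=1/2+cn^{-1/2}$. The entropy is strictly concave in $s$ and maximal at $0$, so the two entropies differ by order $n^{-1/2}$.

*Tails.* Let $g(x)\propto\exp(-1/(1-\|x\|^2))$ on $B(0,1)$. Its smoothness radius is at least a constant times a power of $1-\|x\|$. Hence it satisfies Definition 3 with some constant $L_g$.

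Set $t=n^{-1-\epsilon}$, and fix an integer $m>1/\epsilon$. Let $N$ be the largest multiple of $2^m$ not exceeding $t^{\theta-1}$. Place $N$ disjoint copies of $g$, scaled to radius $cN^{-1/D}$, in the unit cube. Give them masses $tu_1,\dots,tu_N$ with $u_i\in[1,2]$, and put the remaining mass on one disjoint unscaled copy. The resulting density is bounded and has bounded support. Since $\gamma$ is scale invariant,
$$\mathbb P[\gamma(X)\le s]\le L_gs^\theta\big(1+N(2t)^{1-\theta}\big)\le3L_gs^\theta.$$
So the density lies in $\mathcal P$ for large $L$.

Form two multisets of size $2^m$ from the numbers $1+i/(m+1)$, $0\le i\le m+1$, taken with multiplicity $\binom{m+1}i$. One uses the even $i$ and the other the odd $i$. Their power sums agree up to degree $m$. Their sums of $u\log u$ differ, because the $(m+1)$th derivative of $u\log u$ has constant sign.

Divide the $N$ copies into blocks of size $2^m$. Under each hypothesis, assign the corresponding multiset to every block, in an independent uniformly random order. The two entropies differ by at least $c_\epsilon t^\theta$.

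The block counts have the same law under both hypotheses. Given that a block receives at most $m$ samples, so do the samples in it. Indeed, the probability of any assignment of these samples to copies is a symmetric polynomial of degree at most $m$ in the $u_i$, and so is determined by the power sums. Some block receives more than $m$ samples with probability at most $C_\epsilon N(nt)^{m+1}\to0$. The risk is therefore at least $c_\epsilon t^\theta\ge c_\epsilon n^{-\theta-\epsilon}$. ∎

**Corollary 15.** Suppose the densities of $X$, $Y$ and $(X,Y)$ each satisfy the assumptions of part 1 in their own dimension. Then $\hat I=\hat H^w(X)+\hat H^w(Y)-\hat H^w(X,Y)$ satisfies
$$n\,\mathbb E\Big(\hat I-\frac1n\sum_{i=1}^n\log\frac{p_{XY}(X_i,Y_i)}{p_X(X_i)p_Y(Y_i)}\Big)^2\to0.$$

*Proof.* Apply part 1 three times and use the triangle inequality. ∎

## 11. Conclusions and Future Work

The integrated bias of logarithmic $k$-NN distances has twice the exponent of the pointwise bias. Because of this, a single weighted KL estimator is efficient throughout the interior of the region of $(\beta,\theta)$ in which $\sqrt n$-consistent estimation is possible. Below the smoothness threshold, a correction built from the nearer distances recovers the minimax rate.

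The low-smoothness result has two limitations. The estimator $\tilde H$ requires knowledge of $\beta$ and an integration over $x$. Its tail condition is also stronger than our lower bound requires, and we do not know whether it is necessary. It would be useful to extend Theorem 9 to $k$-NN estimators of divergences and Rényi entropies, and to data on manifolds.
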